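\documentclass[a4paper,intlimits]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\var}[2]{[#1]_{2\text{-}\mathrm{var};#2}}
\DeclareMathOperator{\Div}{div}

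\begin{document}

\title[Maximal regularity with rough dependence on time]{On maximal regularity for gradient flows with rough dependence on time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Lions' problem of maximal $L^2$-regularity for evolution equations whose coefficients are irregular in time. We prove maximal regularity for coefficients of finite $q$-variation, $q<2$, and more generally of finite $\omega$-variation with $\int_0^1\omega(r)r^{-3/2}\dd r<\infty$. The result covers symmetric forms, complex operators in divergence form, and nonlinear gradient flows such as the degenerate and the singular $p$-Laplace system. The condition on $\omega$ is necessary, already for a real scalar equation in one space dimension. The coefficient in our counterexample is continuous and lies in $W^{1/q,q}$ in time for every $q>1$. In particular, the critical regularity $H^{1/2}$ does not imply maximal regularity.
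\end{abstract}

\maketitle

\section{Introduction}
Let $\cO\subset\R^n$ be a bounded domain and $T>0$. Given a force $f$, an initial datum $u_0$ and a measurable coefficient $a$ that lies between two positive constants, consider the system
\begin{equation}\label{intro:system}
\begin{aligned}
\partial_t u-\Div\big(a(t,x)S(\nabla u)\big)&=f&&\text{in }(0,T)\times\cO,\\
u&=0&&\text{on }(0,T)\times\partial\cO,\\
u(0)&=u_0&&\text{in }\cO,
\end{aligned}
\end{equation}
where $S(P):=(\kappa+\abs P)^{p-2}P$, $p\in(1,\infty)$ and $\kappa\ge0$. Weak solutions exist without any further assumption on $a$. The system has \emph{maximal regularity} if
\begin{equation}\label{intro:MR}
f\in L^2(0,T;L^2(\cO))\quad\Longrightarrow\quad\partial_tu\in L^2(0,T;L^2(\cO))
\end{equation}
for all initial data of finite energy. We ask how rough the map $t\mapsto a(t,\cdot)\in L^\infty(\cO)$ may be without destroying \eqref{intro:MR}.

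For $p=2$, and more generally for time-dependent symmetric forms on a Hilbert space, the question was raised by Lions \cite{Li61} in 1961; see the survey \cite{ADF17}. Two kinds of sufficient conditions are known. The first asks for half a derivative in time, or slightly more. Ouhabaz and Spina \cite{OS10} assume H\"older continuity with exponent above $1/2$. Haak and Ouhabaz \cite{HO15} allow any modulus of continuity $\omega$ with
\begin{equation}\label{eq:Dini}
\int_0^1\frac{\omega(r)}{r^{3/2}}\dd r<\infty .
\end{equation}
Dier and Zacher \cite{DZ17} treat $W^{1/2+\delta,2}$, and Auscher and Egert \cite{AE16} treat operators in divergence form with half a derivative in $\mathrm{BMO}$. Achache and Ouhabaz \cite{AO19} reach piecewise $H^{1/2}=W^{1/2,2}$, under an additional smallness condition on $\sup_t\int\norm{a(t)-a(s)}^2\abs{t-s}^{-1}\dd s$ over short intervals. The second kind of condition is bounded variation, which admits infinitely many jumps. It is due to Dier \cite{Di15} for symmetric forms and to Fackler \cite{Fa17b} for complex operators in divergence form. On the negative side, Fackler \cite{Fa17a} constructed an abstract symmetric form of class $C^{1/2}$ without maximal regularity. Counterexamples in divergence form, with complex coefficients, were found in \cite{BMV24}.

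To the best of our knowledge, three questions were left open.
\begin{enumerate}
\item Is there a common extension of the results for bounded variation and for H\"older continuity, and what is its optimal form?
\item Does the scale invariant regularity $H^{1/2}$ suffice on its own? The same can be asked for $W^{1/q,q}$ with $1<q<2$; the critical case is discussed in \cite{ADF17,Fa18}.
\item Can one go below bounded variation for nonlinear equations? The classical theory of time-dependent subdifferentials \cite{Ke75,Ya76} requires the energy to have a derivative in time.
\end{enumerate}

We answer all three. Say that $a$ has \emph{finite $\omega$-variation} if there is a non-decreasing function $\mu$, possibly with jumps, such that
\begin{equation}\label{intro:variation}
\norm{a(t)-a(s)}_{L^\infty(\cO)}\le\omega\big(\mu(t)-\mu(s)\big)\qquad\text{for all }s\le t .
\end{equation}
We prove (cf.\ Theorem~\ref{thm:main}, Corollary~\ref{cor:main} and Theorem~\ref{thm:complex}) that \eqref{eq:Dini} and \eqref{intro:variation} imply
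\begin{subequations}\label{intro:result}
\begin{align}
u&\in W^{1,2}(0,T;L^2(\cO)),\\
V(\nabla u)&\in C([0,T];L^2(\cO))\text{ with finite $2$-variation},\label{intro:result-V}
\end{align}
\end{subequations}
where $V(P):=(\kappa+\abs P)^{(p-2)/2}P$. This includes all coefficients of finite $q$-variation with $q<2$. Conversely, if \eqref{eq:Dini} fails, we construct (cf.\ Theorem~\ref{thm:counter}) a real continuous coefficient of finite $\omega$-variation with
\begin{equation*}
a\in\bigcap_{1<q<\infty}W^{1/q,q}\big(0,1;C([0,1])\big)
\end{equation*}
for which \eqref{intro:MR} is false with $n=1$ and $p=2$. So \eqref{eq:Dini} characterizes the admissible moduli, and the answer to the second question is negative.

The positive result rests on an idea from Wichmann's work on the stochastic $p$-Laplace system \cite[Section~3.3]{Wi21}. There the increment of the nonlinear gradient is written as
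\begin{equation*}
\norm{V(\nabla u(t))-V(\nabla u(s))}_{L^2}^2\eqsim-\int_\cO\big(\Div S(\nabla u(t))-\Div S(\nabla u(s))\big)\cdot\big(u(t)-u(s)\big)\dd x,
\end{equation*}
and the equation is inserted into the last factor. In this way the $L^2$-bound of a strong solution gives half a time derivative of $V(\nabla u)$ in a Nikolskii space, while the rough part of the equation is estimated in the energy space. A Nikolskii bound is too weak for us, since $\mu$ may be singular. We therefore combine the idea with the chain rule and obtain the bound \eqref{intro:result-V}, which does not depend on the parametrization of time. This is enough to integrate the energy density against $\mathrm da$ in the sense of Young \cite{Yo38}, and the energy estimate closes.

Pairings of time increments go back at least to Alt and Luckhaus \cite{AL83}. In the linear theory, half a derivative of $\nabla u$ also plays a central role \cite{DZ17,AE16}. Fractional time regularity for systems with a H\"older continuous variable exponent was studied in \cite{BM20}. Our counterexample has a different origin: it combines reiterated laminates with a martingale of Riesz product type.

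Section~\ref{sec:setup} fixes the setting and collects the results that we quote. Section~\ref{sec:main} contains the positive results. We estimate Riemann sums in Section~\ref{sec:sums} and the $2$-variation of the nonlinear gradient in Section~\ref{sec:two-var}. Gradient flows are treated in Section~\ref{sec:flows} and non-symmetric operators in Section~\ref{sec:complex}. The counterexample is constructed in Section~\ref{sec:counter}.

\section{Mathematical setup}\label{sec:setup}
Throughout, $I:=[0,T]$. The notation $A\lesssim B$ means $A\le cB$ with a constant $c$ that depends only on structural constants, and $A\eqsim B$ means $A\lesssim B\lesssim A$.

\subsection{Function spaces}
A \emph{modulus} is a continuous, concave, non-decreasing function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. A \emph{clock} is a non-decreasing function $\mu:I\to\R$. Let $Z$ be a Banach space.

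\begin{definition}
A function $g:I\to Z$ has \emph{finite $\omega$-variation} if there is a clock $\mu$ with $\norm{g(t)-g(s)}_Z\le\omega(\mu(t)-\mu(s))$ for all $s\le t$.
\end{definition}

For $\omega(r)=r^{1/q}$ this is finite $q$-variation in the usual sense, and \eqref{eq:Dini} holds if and only if $q<2$. If \eqref{eq:Dini} holds, we put
\begin{equation*}
D(m):=m^{1/2}\int_0^m\frac{\omega(r)}{r^{3/2}}\dd r .
\end{equation*}
By concavity of $\omega$ and monotonicity of the integral,
\begin{equation}\label{eq:D}
\omega(m)\le D(m),\qquad D(m')\le(m'/m)^{1/2}D(m)\quad\text{for }m'\le m .
\end{equation}
For a compact interval $J$ we write
\begin{equation*}
\var gJ^2:=\sup\sum_i\norm{g(t_i)-g(t_{i-1})}_Z^2,
\end{equation*}
where the supremum runs over all partitions of $J$. This quantity is superadditive in $J$. It dominates the Nikolskii seminorm, because $\int_0^{T-h}\norm{g(t+h)-g(t)}_Z^2\dd t\le h\var gI^2$. Finally, for $q\in(1,\infty)$ and $g:\R\to Z$,
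\begin{equation*}
[g]_q^q:=\int_\R\int_\R\frac{\norm{g(t)-g(s)}_Z^q}{\abs{t-s}^2}\dd s\dd t
\end{equation*}
defines the seminorm of $W^{1/q,q}$. It is invariant under dilations of time.

\subsection{Time-dependent energies}
Let $H$ be a real Hilbert space with inner product $(\cdot,\cdot)$ and norm $\norm\cdot$. Let $X\subset H$ contain $0$. Let $\cV:X\to Z$ be a map, in general nonlinear, with $\cV(0)=0$ and with closed graph in $H\times Z$.

\begin{assumption}\label{ass:energy}
For $t\in I$ the functional $\cJ_t:H\to[0,\infty]$ is convex, lower semicontinuous, and finite exactly on $X$. There are a constant $\Lambda\ge2$, a modulus $\omega$ with \eqref{eq:Dini} and a clock $\mu$ such that the following holds for all $v,w\in X$ and $s\le t$.
\begin{enumerate}[label=(\roman*)]
\item\label{it:growth} (growth) $\Lambda^{-1}\norm{\cV(v)}_Z^2\le\cJ_t(v)\le\Lambda\norm{\cV(v)}_Z^2$.
\item\label{it:coercive} ($\cV$-coercivity) If $\xi\in\partial\cJ_t(v)$, then
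\begin{equation*}
\cJ_t(w)-\cJ_t(v)-(\xi,w-v)\ge\Lambda^{-1}\norm{\cV(w)-\cV(v)}_Z^2 .
\end{equation*}
\item\label{it:time} (dependence on time)
\begin{multline*}
\abs{(\cJ_t-\cJ_s)(v)-(\cJ_t-\cJ_s)(w)}\\
\le\Lambda\,\omega\big(\mu(t)-\mu(s)\big)\big(\norm{\cV(v)}_Z+\norm{\cV(w)}_Z\big)\norm{\cV(v)-\cV(w)}_Z .
\end{multline*}
\end{enumerate}
\end{assumption}

To apply this to \eqref{intro:system} we need the following pointwise estimates. Put $\varphi(r):=\int_0^r(\kappa+s)^{p-2}s\dd s$.

\begin{lemma}[\cite{DE08}]\label{lem:V}
For all matrices $P,Q$ we have $\varphi(\abs P)\eqsim\abs{V(P)}^2$ and
\begin{equation*}
(S(P)-S(Q)):(P-Q)\eqsim\abs{V(P)-V(Q)}^2\eqsim(\kappa+\abs P+\abs Q)^{p-2}\abs{P-Q}^2 .
\end{equation*}
\end{lemma}

\begin{lemma}\label{lem:examples}
Let $\omega$ satisfy \eqref{eq:Dini}. Assumption~\ref{ass:energy} holds in the following two cases.
\begin{enumerate}[label=(\alph*)]
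\item\label{it:pLap} $H=L^2(\cO;\R^d)$, $X=W^{1,p}_0\cap H$, $Z=L^2$, $\cV(v)=V(\nabla v)$ and
\begin{equation*}
\cJ_t(v)=\int_\cO a(t,x)\varphi(\abs{\nabla v})\dd x,
\end{equation*}
where $a:I\to L^\infty(\cO)$ has finite $\omega$-variation and lies between two positive constants.
\item\label{it:forms} $X=Z$ is a Hilbert space that is densely and continuously embedded in $H$, $\cV$ is the identity, and $\cJ_t(v)=\frac12\mathfrak a_t(v,v)$. Here the forms $\mathfrak a_t$ are symmetric, uniformly bounded and uniformly coercive on $X$, and $t\mapsto\mathfrak a_t$ has finite $\omega$-variation in the norm of bilinear forms on $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Case \ref{it:forms} follows by expanding the squares. In case \ref{it:pLap}, lower semicontinuity and \ref{it:growth} are standard. The graph of $\cV$ is closed, since convergence of $V(\nabla v_k)$ in $L^2$ implies convergence of $\nabla v_k$ in $L^p$. Moreover, $\xi\in\partial\cJ_t(v)$ if and only if $(\xi,w)=\int_\cO aS(\nabla v):\nabla w\dd x$ for all $w\in X$. With $P_\theta:=P+\theta(Q-P)$, Lemma~\ref{lem:V} gives
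\begin{align*}
\varphi(\abs Q)-\varphi(\abs P)-S(P):(Q-P)&\ge\int_{1/2}^1(S(P_\theta)-S(P)):(Q-P)\dd\theta\\
&\gtrsim\abs{V(P)-V(Q)}^2,
\end{align*}
which proves \ref{it:coercive}. It also gives
\begin{equation*}
\abs{\varphi(\abs P)-\varphi(\abs Q)}\le\varphi'(\abs P+\abs Q)\abs{P-Q}\lesssim(\abs{V(P)}+\abs{V(Q)})\abs{V(P)-V(Q)},
\end{equation*}
and \ref{it:time} follows by H\"older's inequality.
\end{proof}

\subsection{Weak and strong solutions}
\begin{definition}
A pair $(u,\xi)\in W^{1,2}(I;H)\times L^2(I;H)$ is \emph{admissible} if $\xi(t)\in\partial\cJ_t(u(t))$ for almost all $t$. A function $u$ is a \emph{strong solution} of
\begin{equation}\label{eq:flow}
u'+\partial\cJ_t(u)\ni f,\qquad u(0)=u_0,
\end{equation}
if $u(0)=u_0$ and $(u,f-u')$ is admissible.
\end{definition}

In both cases of Lemma~\ref{lem:examples} a strong solution is a weak solution in the usual variational sense, and weak solutions are unique by monotonicity. For linear equations with bounded measurable coercive coefficients, the weak solution exists in $L^2(I;X)\cap W^{1,2}(I;X')$ and depends continuously on the data \cite{Li61}. Autonomous gradient flows are covered by the following classical result.

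\begin{theorem}[\cite{Br73} Lemme 3.3 and Th\'eor\`eme 3.6]\label{thm:Brezis}
Let $\cJ_t=\cJ$ be independent of $t$. For $\cJ(u_0)<\infty$ and $f\in L^2(I;H)$, problem \eqref{eq:flow} has a unique strong solution. For every admissible pair $(u,\xi)$, the function $t\mapsto\cJ(u(t))$ is finite and absolutely continuous on $I$, with derivative $(\xi,u')$.
\end{theorem}

We call a family of energies \emph{simple} if $t\mapsto\cJ_t$ and $\mu$ are right continuous step functions with finitely many jumps. Let $\pi_k(t)$ be the largest point of $\frac Tk\mathbb Z$ not exceeding $t$. Then $\cJ^k_t:=\cJ_{\pi_k(t)}$ is simple and satisfies Assumption~\ref{ass:energy} with the clock $\mu_k:=\mu\circ\pi_k$ and the same $\Lambda$ and $\omega$.

\section{Maximal regularity for strong solutions}\label{sec:main}
Assumption~\ref{ass:energy} is in force in Sections~\ref{sec:sums}--\ref{sec:flows}. Implicit constants depend only on $\Lambda$. We first derive estimates for simple energies that do not depend on the number of jumps.

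\subsection{Stability of Riemann sums}\label{sec:sums}
The first lemma is proved by Young's method of removing points \cite{Yo38}.

\begin{lemma}\label{lem:Young}
Let $v:[s,t]\to X$. Put $M:=\sup_{[s,t]}\norm{\cV(v)}_Z$, $\nu:=\var{\cV(v)}{[s,t]}$ and $m:=\mu(t)-\mu(s)$, and assume $\nu<\infty$. For every partition $s=s_0<\dots<s_{l+1}=t$ and for $\theta\in\{s,t\}$,
\begin{equation*}
\Big|\sum_{j=1}^{l+1}(\cJ_{s_j}-\cJ_{s_{j-1}})(v(s_j))-(\cJ_t-\cJ_s)(v(\theta))\Big|\lesssim M\nu D(m).
\end{equation*}
\end{lemma}
\begin{proof}
By \ref{it:time} we may assume $m,\nu>0$. Suppose that the partition has $k\ge1$ interior points. Averaging over them, we find one, $s_j$, with
\begin{equation*}
\frac{\mu(s_j)-\mu(s_{j-1})}m+\frac{\norm{\cV(v(s_{j+1}))-\cV(v(s_j))}_Z^2}{\nu^2}\le\frac2k .
\end{equation*}
Removing $s_j$ changes the sum by
\begin{equation*}
\abs{(\cJ_{s_j}-\cJ_{s_{j-1}})(v(s_j))-(\cJ_{s_j}-\cJ_{s_{j-1}})(v(s_{j+1}))}\lesssim M\nu\,k^{-1/2}\omega(2m/k).
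\end{equation*}
By concavity,
\begin{equation*}
k^{-1/2}\omega(2m/k)\lesssim m^{1/2}\int_{m/(k+1)}^{m/k}\omega(r)r^{-3/2}\dd r .
\end{equation*}
Removing all interior points one after the other proves the claim for $\theta=t$. Replacing $v(t)$ by $v(s)$ costs at most $2\Lambda M\nu\,\omega(m)$, and $\omega(m)\le D(m)$.
\end{proof}

\subsection{Finite $2$-variation of the nonlinear gradient}\label{sec:two-var}
For an admissible pair $(u,\xi)$ and $J=[s,t]$ we abbreviate
\begin{gather*}
\cE_J:=\int_J\norm\xi^2+\norm{u'}^2\dd r,\qquad m_J:=\mu(t)-\mu(s),\\
M_J:=\sup_J\norm{\cV(u)}_Z,\qquad\nu_J:=\var{\cV(u)}J .
\end{gather*}
The next proposition is our version of the increment estimate in \cite{Wi21}.

\begin{proposition}[$2$-variation estimate]\label{prop:two-var}
Let the energies be simple and let $(u,\xi)$ be admissible. Then $M_I$ and $\nu_I$ are finite. For every $J=[s,t]\subset I$ and $r\in\{s,t\}$,
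\begin{gather}
\Big|\cJ_r(u(t))-\cJ_r(u(s))-\int_s^t(\xi,u')\dd\sigma\Big|\lesssim M_J\nu_JD(m_J),\label{eq:chain}\\
\nu_J^2\lesssim\cE_J+M_J^2D(m_J)^2 .\label{eq:two-var}
\end{gather}
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:Brezis} and \ref{it:growth}, $u(t)\in X$ for all $t$, and $M_I<\infty$. Let $J=[s,t]$ with $s<t$. Choose $r\in(s,t)$ such that
\begin{equation*}
\xi(r)\in\partial\cJ_r(u(r))\qquad\text{and}\qquad(t-s)\norm{\xi(r)}^2\le\int_s^t\norm\xi^2\dd\sigma .
\end{equation*}
For $\theta\in\{s,t\}$ we have $u(\theta)-u(r)=\int_r^\theta u'\dd\sigma$. Hence the $\cV$-coercivity gives
\begin{align*}
\Lambda^{-1}\norm{\cV(u(\theta))-\cV(u(r))}_Z^2&\le\int_r^\theta(\xi(\sigma)-\xi(r),u'(\sigma))\dd\sigma\\
&\quad+\Big(\cJ_r(u(\theta))-\cJ_r(u(r))-\int_r^\theta(\xi,u')\dd\sigma\Big)\\
&=:\mathrm I_\theta+\mathrm{II}_\theta .
\end{align*}
By H\"older's inequality and the choice of $r$, $\abs{\mathrm I_\theta}\le\cE_J$. Therefore
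\begin{equation}\label{eq:increment}
\norm{\cV(u(t))-\cV(u(s))}_Z^2\lesssim\cE_J+\abs{\mathrm{II}_s}+\abs{\mathrm{II}_t}.
\end{equation}
If the energy does not jump in $(s,t)$, then $\mathrm{II}_s=\mathrm{II}_t=0$ by Theorem~\ref{thm:Brezis}. So $\cV(u)$ has finite $2$-variation on the closed interval between two consecutive jumps, and $\nu_I<\infty$.

Now let $(s_j)$ be a partition of $J$ that contains all jumps. Theorem~\ref{thm:Brezis}, applied on each piece, yields
\begin{equation*}
\cJ_t(u(t))-\cJ_s(u(s))=\int_s^t(\xi,u')\dd\sigma+\sum_j(\cJ_{s_j}-\cJ_{s_{j-1}})(u(s_j)).
\end{equation*}
Subtract $(\cJ_t-\cJ_s)(u(t))$, respectively $(\cJ_t-\cJ_s)(u(s))$, from both sides. Then Lemma~\ref{lem:Young} gives \eqref{eq:chain}.

We apply \eqref{eq:chain} on $[s,r]$ and on $[r,t]$ to bound $\mathrm{II}_s$ and $\mathrm{II}_t$. Thus \eqref{eq:increment} becomes
\begin{equation*}
\norm{\cV(u(t))-\cV(u(s))}_Z^2\lesssim\cE_J+M_J\nu_JD(m_J).
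\end{equation*}
Use this on the pieces $J_i$ of an arbitrary partition of $J$ and sum. By \eqref{eq:D}, the Cauchy--Schwarz inequality and $\sum_i\nu_{J_i}^2\le\nu_J^2$, we have $\sum_i\nu_{J_i}D(m_{J_i})\le\nu_JD(m_J)$. Consequently
\begin{equation*}
\nu_J^2\lesssim\cE_J+M_J\nu_JD(m_J).
\end{equation*}
Since $\nu_J<\infty$, Young's inequality implies \eqref{eq:two-var}.
\end{proof}

\begin{proposition}[A priori estimate]\label{prop:apriori}
Let the energies be simple, let $(u,\xi)$ be admissible and let $f\in L^2(I;H)$. Assume that
\begin{equation}\label{eq:dissipation}
(\xi,u')+\Lambda^{-1}\big(\norm\xi^2+\norm{u'}^2\big)\le\Lambda\norm f^2\qquad\text{a.e.\ in }I.
\end{equation}
Then
\begin{equation}\label{eq:apriori}
\cE_I+M_I^2+\nu_I^2\le C\Big(\norm{\cV(u(0))}_Z^2+\norm f_{L^2(I;H)}^2\Big),
\end{equation}
where $C$ depends only on $\Lambda$, $\omega$ and an upper bound for $\mu(T)-\mu(0)$.
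\end{proposition}
\begin{proof}
Let $J=[s,t]$ with $m_J\le m_0$. Apply \eqref{eq:chain} with $r=s$ on all intervals $[s,t']\subset J$. By \eqref{eq:dissipation} and \ref{it:growth},
\begin{equation*}
\cE_J+M_J^2\lesssim\norm{\cV(u(s))}_Z^2+\norm f_{L^2(J;H)}^2+M_J\nu_JD(m_0).
\end{equation*}
Fix $m_0=m_0(\Lambda,\omega)>0$ so small that $D(m_0)\le1$ and that, by \eqref{eq:two-var}, the last term can be absorbed. We obtain
\begin{equation}\label{eq:local}
\cE_J+M_J^2+\nu_J^2\lesssim\norm{\cV(u(s))}_Z^2+\norm f_{L^2(J;H)}^2 .
\end{equation}
Put $T_0:=0$. Let $T_{j+1}$ be the first time at which $\mu-\mu(T_j)>m_0$, or $T$ if there is no such time. We reach $T$ after at most $1+(\mu(T)-\mu(0))/m_0$ steps. On $[T_j,T_{j+1}]$ we may replace $\cJ_t$ and $\mu$ at the right endpoint by their left limits, since this does not affect admissibility. So \eqref{eq:local} holds on each of these intervals, and iteration gives \eqref{eq:apriori}.
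\end{proof}

\subsection{Gradient flows}\label{sec:flows}
We can now prove the first main result.

\begin{theorem}[Maximal regularity]\label{thm:main}
Let Assumption~\ref{ass:energy} be satisfied. For every $u_0\in X$ and $f\in L^2(I;H)$, problem \eqref{eq:flow} has a unique strong solution $u$. It satisfies $\cV(u)\in C(I;Z)$ and
\begin{equation}\label{eq:main}
\norm{u'}_{L^2(I;H)}^2+\sup_I\norm{\cV(u)}_Z^2+\var{\cV(u)}I^2\le C\Big(\norm{\cV(u_0)}_Z^2+\norm f_{L^2(I;H)}^2\Big),
\end{equation}
where $C$ depends only on $\Lambda$, $\omega$ and $\mu(T)-\mu(0)$.
\end{theorem}
\begin{proof}
Uniqueness follows from the monotonicity of $\partial\cJ_t$. Applying Theorem~\ref{thm:Brezis} successively, we obtain a strong solution $u_k$ for the simple energies $\cJ^k_t$. Put $\xi_k:=f-u_k'$. Then
\begin{equation*}
(\xi_k,u_k')+\tfrac12\big(\norm{\xi_k}^2+\norm{u_k'}^2\big)=\tfrac12\norm f^2,
\end{equation*}
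so \eqref{eq:dissipation} holds. By Proposition~\ref{prop:apriori}, the $u_k$ satisfy \eqref{eq:main} uniformly in $k$. Let $M$ be a common bound for $\norm{\cV(u_k)}_Z$.

Using \ref{it:coercive} once for $\cJ^k_t$ and once for $\cJ^l_t$, we get
\begin{equation*}
\frac12\frac{\mathrm d}{\mathrm dt}\norm{u_k-u_l}^2+\frac2\Lambda\norm{\cV(u_k)-\cV(u_l)}_Z^2\le(\cJ^k_t-\cJ^l_t)(u_l)-(\cJ^k_t-\cJ^l_t)(u_k).
\end{equation*}
By \ref{it:time} the right-hand side is at most $4\Lambda M^2\omega(\abs{\mu_k-\mu_l})$. This is bounded and tends to zero at every continuity point of $\mu$. Hence $u_k\to u$ in $C(I;H)$, and $\cV(u_k)$ converges in $L^2(I;Z)$. Moreover, $u\in W^{1,2}(I;H)$ and $\xi_k\rightharpoonup\xi:=f-u'$ in $L^2(I;H)$.

Pass to a subsequence such that $\cV(u_k(t))$ converges for all $t$ in a set $G$ of full measure. Since the graph of $\cV$ is closed, the limit is $\cV(u(t))$. Thus \eqref{eq:main} holds with the supremum and the partitions restricted to $G$. Let $t\in I$, and let $t_j\in G$ converge monotonically to $t$. The bound on the $2$-variation shows that $\cV(u(t_j))$ is a Cauchy sequence. By closedness, $u(t)\in X$ and $\cV(u(t_j))\to\cV(u(t))$. It follows that $\cV(u)$ is continuous and that \eqref{eq:main} holds.

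It remains to identify $\xi$. Along a further subsequence, $\norm{\xi_k}\norm{u_k-u}\to0$ almost everywhere. For almost every $t$ and all $w\in X$,
\begin{equation*}
(\xi_k(t),w-u(t))\le\cJ^k_t(w)-\cJ^k_t(u_k(t))+\norm{\xi_k(t)}\norm{u_k(t)-u(t)} .
\end{equation*}
By \ref{it:time} we have $\abs{\cJ^k_t(v)-\cJ_t(v)}\le\Lambda\,\omega(\mu(t)-\mu_k(t))\norm{\cV(v)}_Z^2$. Together with lower semicontinuity this gives, outside a null set that is independent of $w$,
\begin{equation*}
\limsup_{k\to\infty}(\xi_k(t),w-u(t))\le\cJ_t(w)-\cJ_t(u(t)).
\end{equation*}
By Mazur's lemma, convex combinations of the tails of $(\xi_k)$ converge to $\xi$ almost everywhere. Therefore $\xi(t)\in\partial\cJ_t(u(t))$ for almost all $t$.
\end{proof}

Lemma~\ref{lem:examples} turns this into the following statements.

\begin{corollary}\label{cor:main}
Let $\omega$ satisfy \eqref{eq:Dini}.
\begin{enumerate}[label=(\alph*)]
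\item Let $p\in(1,\infty)$ and $\kappa\ge0$. Let $a:I\to L^\infty(\cO)$ have finite $\omega$-variation and lie between two positive constants. For $u_0\in W^{1,p}_0\cap L^2$ and $f\in L^2(I;L^2)$, the weak solution of \eqref{intro:system} satisfies \eqref{intro:result}.
\item Let $\mathfrak a_t$ be uniformly bounded and coercive symmetric forms on $X$ of finite $\omega$-variation. For $u_0\in X$ and $f\in L^2(I;H)$, the weak solution of $(u',\cdot)+\mathfrak a_t(u,\cdot)=(f,\cdot)$, $u(0)=u_0$, belongs to $W^{1,2}(I;H)\cap C(I;X)$.
\end{enumerate}
\end{corollary}

\begin{remark}
For symmetric forms, the choice $\omega(r)=r$ gives the maximal regularity in \cite{Di15}, and $\mu(t)=t$ gives the $L^2$-results of \cite{OS10,HO15}. The class $W^{1/2+\delta,2}$ of \cite{DZ17} is included as well, because its elements have finite $q$-variation for some $q<2$ \cite{FV06}.

A coefficient such as $a(t,x)=2+b(x)\sin L_t$ is covered by none of the earlier results quoted in the introduction. Here $0\ne b\in L^\infty(\cO)$, $\abs b\le1$, and $L$ is a typical path of a symmetric stable L\'evy process with index in $(1,2)$. Such a path has a dense set of jumps and infinite variation, but it has finite $q$-variation for some $q<2$.

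No regularity of $\partial\cO$, or of $a$ in $x$, is needed. On the other hand, our class of coefficients does not contain those of \cite{AE16} and \cite{AO19}.
\end{remark}

\subsection{Non-symmetric operators}\label{sec:complex}
Proposition~\ref{prop:apriori} does not require the equation to be a gradient flow. It suffices to find energies for which \eqref{eq:dissipation} holds.

Let $\cO$ be a bounded Lipschitz domain, $n\ge2$ and $\alpha\in(0,1]$. Denote by $\mathcal M_\alpha$ the set of all $b\in L^\infty(\cO;\mathbb C^{n\times n})$ with $\abs b\le\alpha^{-1}$ and $\operatorname{Re}\,b\zeta\cdot\bar\zeta\ge\alpha\abs\zeta^2$ for all $\zeta\in\mathbb C^n$. Let $A_b:=-\Div b\nabla$ with Dirichlet boundary conditions. We use the solution of the Kato problem \cite{AT03} and McIntosh's square function estimate \cite{Mc86}. Together they state that
\begin{equation}\label{eq:Kato}
\int_0^\infty\norm{A_be^{-rA_b}v}_{L^2}^2\dd r\eqsim\norm{A_b^{1/2}v}_{L^2}^2\eqsim\norm{\nabla v}_{L^2}^2\qquad\text{for }v\in W^{1,2}_0,
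\end{equation}
with constants depending only on $\alpha$ and $\cO$. Perturbation within the class of complex coefficients is also used in \cite{Fa17b}, which treats $\omega(r)=r$.

\begin{theorem}[Complex coefficients]\label{thm:complex}
Let $\omega$ satisfy \eqref{eq:Dini}, and let $a:I\to\mathcal M_\alpha$ have finite $\omega$-variation in $L^\infty$. For $u_0\in W^{1,2}_0$ and $f\in L^2(I;L^2)$, the weak solution of $u'+A_{a(t)}u=f$, $u(0)=u_0$, satisfies \eqref{eq:main} with $H=L^2$ and $\cV=\nabla$. Here $C$ also depends on $\alpha$ and $\cO$.
\end{theorem}
\begin{proof}
Regard $H=L^2(\cO;\mathbb C)$ as a real Hilbert space, and let $X=W^{1,2}_0$. Define $\Theta_b:X\to L^2(0,\infty;L^2)$ by $(\Theta_bv)(r):=A_be^{-rA_b}v$, and put $\cJ_t(v):=\frac12\norm{\Theta_{a(t)}v}^2$. By \eqref{eq:Kato}, \ref{it:growth} and \ref{it:coercive} hold. For \ref{it:time} it suffices to show
\begin{equation}\label{eq:Lipschitz}
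\norm{\Theta_{b_1}v-\Theta_{b_0}v}\lesssim\norm{b_1-b_0}_{L^\infty}\norm{\nabla v}_{L^2}\qquad\text{for }b_0,b_1\in\mathcal M_\alpha .
\end{equation}
Let $b_z:=b_0+z(b_1-b_0)$. Then $b_z\in\mathcal M_{\alpha/2}$ for all complex $z$ with $\abs z<R:=\alpha/(2\norm{b_1-b_0}_{L^\infty})$. The weak solution $r\mapsto e^{-rA_{b_z}}v$ depends holomorphically on $z$, as a Neumann series shows. Its time derivative $-\Theta_{b_z}v$ is bounded in $L^2(0,\infty;L^2)$ by \eqref{eq:Kato}, so it is holomorphic too. If $R>1$, the Schwarz lemma gives \eqref{eq:Lipschitz}. If $R\le1$, then \eqref{eq:Lipschitz} follows from \eqref{eq:Kato} directly.

For $A=A_b$ define a real linear operator $B_b$ on $H$ by
\begin{equation*}
(B_bg,w):=\int_0^\infty(e^{-rA}g,Ae^{-rA}w)\dd r .
\end{equation*}
The energy estimate $\int_0^\infty\norm{\nabla e^{-rA}g}^2\dd r\le\norm g^2/(2\alpha)$ shows that $\norm{B_b}\le\alpha^{-2}$. Furthermore, $(B_bg,g)=\frac12\norm g^2$. If $b=a(t)$ and $v$ lies in the domain of $A_b$, then $B_bA_bv\in\partial\cJ_t(v)$.

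Let $u_k$ be the solution for the coefficient $a_k:=a\circ\pi_k$. By autonomous maximal regularity \cite{dS64} and \eqref{eq:Kato}, both $u_k'$ and $A_{a_k}u_k$ lie in $L^2(I;H)$ on the first time step. Theorem~\ref{thm:Brezis} shows that the value at its end lies in $X$, so the same holds on all steps. With $\xi_k:=B_{a_k}A_{a_k}u_k$, the pair $(u_k,\xi_k)$ is admissible for $\cJ^k_t$, and
\begin{equation*}
(\xi_k,u_k')=(\xi_k,f)-\tfrac12\norm{A_{a_k}u_k}^2,\qquad\norm{\xi_k}+\norm{u_k'}\lesssim\norm{A_{a_k}u_k}+\norm f .
\end{equation*}
So \eqref{eq:dissipation} holds after enlarging $\Lambda$, and Proposition~\ref{prop:apriori} applies. Since $a_k\to a$ in $L^2(I;L^\infty)$, every weak limit point of $(u_k)$ is the weak solution $u$. In particular, $u_k(t)\rightharpoonup u(t)$ in $X$ for each $t$. The estimate follows by weak lower semicontinuity.
\end{proof}

\section{Optimality}\label{sec:counter}
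In this section $\omega$ is a modulus for which \eqref{eq:Dini} fails. We consider
\begin{equation}\label{eq:1d}
\partial_tu-\partial_x(a\,\partial_xu)=f\quad\text{in }(0,1)^2,\qquad u(t,0)=u(t,1)=0,\qquad u(0,x)=0 .
\end{equation}
The second main result reads as follows.

\begin{theorem}[Failure of maximal regularity]\label{thm:counter}
There are $a\in C([0,1]^2)$ with $\frac12\le a\le2$ and $f\in L^2((0,1)^2)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The map $t\mapsto a(t,\cdot)\in C([0,1])$ has finite $\omega$-variation, with a continuous clock.
\item It belongs to $W^{1/q,q}(0,1;C([0,1]))$ for every $q\in(1,\infty)$.
\item The weak solution of \eqref{eq:1d} does not satisfy $\partial_tu\in L^2((0,1)^2)$.
\end{enumerate}
\end{theorem}

The idea is the following. Suppose that $a$ oscillates on widely separated spatial scales and changes during a short time. The coarse scales of $\partial_xu$ have no time to move, whereas the fine scales adjust so that the flux $a\,\partial_xu$ stays coarse. If the changes happen faster and faster, one scale after the other freezes. This makes $\norm{\partial_xu}_{L^2}$ large at almost no cost in $f$. A small final oscillation of $a$ then converts a part of this energy into $\partial_tu$.

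\subsection{Amplification of the energy}
Let $\T:=\R/\mathbb Z$ and $r_j(y):=\cos(2\pi y_j)$ for $y\in\T^K$. Let $\E_k$ denote integration over $y_{k+1},\dots,y_K$, and put $\E:=\E_0$. A \emph{loop} is a sequence $\rho_0,\dots,\rho_K$ of smooth functions of $(r_1,\dots,r_K)$ with $\rho_0=\rho_K=1$ and $\abs{\rho_k-1}\le\frac12$. We associate with it the positive martingale
\begin{equation}\label{eq:martingale}
z_0:=1,\qquad z_k:=z_{k-1}\frac{\E_k\rho_k}{\E_{k-1}\rho_k}\quad(1\le k\le K).
\end{equation}

\begin{lemma}\label{lem:loop}
Let $\eps\in(0,\frac14]$ and $\Gamma>1$. There are a loop with $\E z_K^2\ge\Gamma$ and numbers $0=m_0<\dots<m_K\le\eps$ such that the piecewise affine path $P$ with $P(m_k)=\rho_k$ satisfies
\begin{equation*}
\norm{P(m)-1}_\infty\le\eps,\qquad\norm{P(m)-P(m')}_\infty\le4\,\omega(\abs{m-m'}).
\end{equation*}
\end{lemma}
\begin{proof}
\emph{Step 1: coefficients.} Let $\omega'$ be the right derivative of $\omega$. Put $d_\ell:=\omega'(2^{-\ell})$ and $c_\ell:=2^{-\ell}(d_\ell-d_{\ell-1})\ge0$. Then
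\begin{equation}\label{eq:c-upper}
\sum_{\ell\ge1}c_\ell\min\{1,2^\ell h\}=\int_0^h\sum_{\ell\ge1:\,2^{-\ell}>s}(d_\ell-d_{\ell-1})\dd s\le\omega(h).
\end{equation}
On the other hand, $\omega'\le d_\ell$ on $[2^{-\ell},2^{1-\ell})$. By Fubini's theorem,
\begin{equation*}
\int_0^1\frac{\omega(r)}{r^{3/2}}\dd r\le2\int_0^1\frac{\omega'(s)}{s^{1/2}}\dd s\lesssim d_0+\sum_{\ell\ge1}2^{\ell/2}c_\ell .
\end{equation*}
Hence $\sum_\ell2^{\ell/2}c_\ell=\infty$.

\emph{Step 2: a fixed gain on an arbitrarily short interval.} Let $\ell_0\ge1$ satisfy $2\omega(2^{-\ell_0})\le\eps$. Choose $\ell_1\ge\ell_0$ with
\begin{equation}\label{eq:levels}
\sum_{\ell=\ell_0}^{\ell_1}2^{(\ell-\ell_0)/2}c_\ell>4 .
\end{equation}
Put $K:=2^{\ell_1+1-\ell_0}$ and $m_k:=k2^{-\ell_1-1}$. Consider the dyadic intervals $Q\subset(0,2^{-\ell_0}]$, closed on the right, of length $2^{-\ell}$ with $\ell_0\le\ell\le\ell_1$. Such an interval contains $K_\ell:=2^{\ell_1+1-\ell}$ of the points $m_k$. Let $\psi_Q$ be the symmetric tent function of height one over $Q$, and define
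\begin{equation*}
F_Q:=\tanh\Big(K_\ell^{-1/2}\sum_{m_k\in Q}r_k\Big),\qquad P(m):=1+\sum_{\ell=\ell_0}^{\ell_1}c_\ell\sum_{\abs Q=2^{-\ell}}\psi_Q(m)F_Q .
\end{equation*}
The inner sum is bounded by $1$ and is $2^{\ell+1}$-Lipschitz in $m$. By \eqref{eq:c-upper}, $P$ has the modulus $2\omega$. It equals $1$ at both endpoints, so $\norm{P-1}_\infty\le\eps$. It is affine between the points $m_k$, and $\rho_k:=P(m_k)$ is a loop.

Let $m_k\in Q$ with $\abs Q=2^{-\ell}$. Write $F_Q=\tanh(Y+K_\ell^{-1/2}r_k)$, where $Y$ does not depend on $y_k$. Since $r_k$ has mean zero, the mean value theorem gives
\begin{equation*}
\tfrac12\tanh'(2)K_\ell^{-1/2}\mathbf 1_{\{\abs Y\le1\}}\le\int_\T F_Qr_k\dd y_k\le K_\ell^{-1/2}.
\end{equation*}
As $\E Y^2\le\frac12$, the set $\{\abs Y\le1\}$ has measure at least $\frac12$. Put
\begin{equation*}
X_k:=\E_{k-1}(\rho_kr_k),\qquad\beta_k:=\sum_{\ell=\ell_0}^{\ell_1}c_\ell K_\ell^{-1/2}\sum_{\abs Q=2^{-\ell}}\psi_Q(m_k),\qquad c_*:=\frac{\tanh'(2)}8 .
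\end{equation*}
We have shown that $0\le X_k\le\beta_k$ and $\E X_k\ge2c_*\beta_k$.

Suppose that $\norm{z_K-1}_{L^2}\le c_*$. Then also $\norm{z_{k-1}-1}_{L^2}\le c_*$, and
\begin{equation*}
\E(z_Kr_k)=\E(z_kr_k)=\E\Big(\frac{z_{k-1}X_k}{\E_{k-1}\rho_k}\Big)\ge\frac12\E(z_{k-1}X_k)\ge\frac{c_*}2\beta_k .
\end{equation*}
On each level the tent functions sum to $K/2$ over the points $m_k$. The function $K^{-1/2}\sum_kr_k$ has mean zero and $L^2$-norm at most $1$. Therefore
\begin{equation*}
\norm{z_K-1}_{L^2}\ge K^{-1/2}\sum_k\E(z_Kr_k)\ge\frac{c_*}4\sum_{\ell=\ell_0}^{\ell_1}2^{(\ell-\ell_0)/2}c_\ell>c_*
\end{equation*}
by \eqref{eq:levels}, a contradiction. Thus $\E z_K^2>1+c_*^2$.

\emph{Step 3: repetition.} Choose $L\in\mathbb N$ with $(1+c_*^2)^L\ge\Gamma$, and take $\ell_0$ so large that also $L2^{-\ell_0}\le\eps$. Concatenate $L$ copies of the loop from Step~2, using new variables for each copy. The final martingale is the product of $L$ independent copies, so its second moment is at least $\Gamma$. Each copy starts and ends at $1$, so the concatenated path has the modulus $4\omega$.
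\end{proof}

\subsection{Coefficients with a large regularity constant}
We need two elementary estimates. Let $1=\lambda_0\le\lambda_1\le\dots\le\lambda_K$ be integers and write $\lambda x:=(\lambda_1x,\dots,\lambda_Kx)\in\T^K$. If $g\in C^1(\T^K)$ satisfies $\E_kg=0$, and $\zeta\in C^1([0,1])$, then
\begin{equation}\label{eq:oscillation}
\sup_{x\in[0,1]}\Big|\int_0^x\zeta(x')g(\lambda x')\dd x'\Big|\le C_K\norm\zeta_{C^1}\norm g_{C^1}\sum_{j>k}\frac{\lambda_{j-1}}{\lambda_j}.
\end{equation}
Indeed, $g=\sum_{j>k}(\E_jg-\E_{j-1}g)$. The $j$-th term has the form $\partial_jG_j(y_1,\dots,y_j)$ with a periodic $G_j$, and
\begin{equation*}
(\partial_jG_j)(\lambda x)=\lambda_j^{-1}\Big(\frac{\mathrm d}{\mathrm dx}G_j(\lambda x)-\sum_{i<j}\lambda_i(\partial_iG_j)(\lambda x)\Big).
\end{equation*}
Integration by parts gives \eqref{eq:oscillation}.

Next, fix a smooth non-decreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For $\tau>0$ and $M\ge1$ put $\eta_{\tau,M}(t):=\chi(M^{-1}\log(\tau/\abs t))$. This function vanishes for $\abs t\ge\tau$ and equals $1$ for $\abs t\le e^{-M}\tau$. It is even, so in logarithmic variables
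\begin{equation}\label{eq:capacity}
[\eta_{\tau,M}]_q^q\le\int_\R\int_\R\frac{\abs{\chi(\frac{s+h}M)-\chi(\frac sM)}^q}{\sinh^2(h/2)}\dd s\dd h\le C_qM^{1-q}\qquad(1<q<\infty).
\end{equation}

\begin{lemma}\label{lem:block}
Let $J\subset(0,1)$ be a non-trivial compact interval and $\eps\in(0,\frac14]$. There is a smooth function $a$ on $\R\times[0,1]$, equal to $1$ for $t\notin J$, with the following properties. The constant $C_0$ is absolute, and $C_q$ depends only on $q$.
\begin{enumerate}[label=(\roman*)]
\item\label{it:small} $\norm{a-1}_\infty\le C_0\eps$, and $[a]_q\le C_q\eps$ for all $q\ge1+\eps$, where $Z=C([0,1])$.
\item\label{it:clock} $\norm{a(t)-a(s)}_\infty\le C_0\,\omega(\mu(t)-\mu(s))$ for $s\le t$, where $\mu$ is a continuous clock with values in $[0,3\eps]$.
\item\label{it:large} There are $t_*\in J$ and a continuous function $u$ on $[0,t_*]\times[0,1]$, smooth in $x$ and piecewise smooth in $t$, that vanishes before $J$ and for $x\in\{0,1\}$, and satisfies
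\begin{equation*}
\norm{\partial_tu}_{L^2}>\eps^{-1}\norm{\partial_tu-\partial_x(a\,\partial_xu)}_{L^2}.
\end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
After a translation of time, $J=[-2\tau,2\tau]$. Fix $0\ne\theta\in C_c^\infty((-1,1))$ with $\norm\theta_{C^2}\le1$, and put $\delta:=\min\{\eps,\omega(\eps)\}>0$. Take the loop of Lemma~\ref{lem:loop} for a number $\Gamma$, which will be fixed in terms of $\tau$, $\eps$ and $\delta$. Below, $C_\rho$ denotes constants that depend only on this loop. Choose $M\ge1$ with $KM^{-\eps/(1+\eps)}\le\eps$.

\emph{Step 1: the coefficient.} Let $\sigma\in(0,1)$ be small. We choose $\tau_0,\lambda_1,\tau_1,\dots,\tau_{K-1},\lambda_K$ in this order. With $\eta_k:=\eta_{\tau_k,M}$ we require
\begin{equation}\label{eq:scales}
\tau_0\le\tau,\quad\tau_k\le e^{-M}\tau_{k-1},\quad\tau_k\lambda_k^2\le\sigma,\quad\frac{\lambda_{j-1}}{\lambda_j}\Big(1+\sum_{k<j}\norm{\eta_k'}_{L^2}\Big)\le\sigma .
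\end{equation}
Last of all we take a large $N\in2\pi\mathbb N$ with $\tau_K:=N^{-2}\le e^{-M}\tau_{K-1}$. Define
\begin{gather*}
\rho(t):=1+\sum_{k=0}^{K-1}\eta_k(t)(\rho_{k+1}-\rho_k),\qquad b(t,x):=\frac{1-\delta\theta'(N^2t)\cos(Nx)}{1+\delta\theta(N^2t)\cos(Nx)},\\
a(t,x):=\frac{b(t,x)}{\rho(t)(\lambda x)} .
\end{gather*}
For $\tau_{k+1}\le\abs t\le\tau_k$ we have $\rho(t)=\rho_k+\eta_k(t)(\rho_{k+1}-\rho_k)$ and $b=1$. For $\abs t\le\tau_K$ we have $\rho(t)=1$. In particular, $\norm{a-1}_\infty\lesssim\eps$, and
\begin{equation*}
\norm{a(t)-a(s)}_\infty\lesssim\norm{\rho(t)-\rho(s)}_\infty+\norm{b(t)-b(s)}_\infty .
\end{equation*}
By \eqref{eq:capacity}, $[\rho]_q\le C_qKM^{1/q-1}\le C_q\eps$ for $q\ge1+\eps$. By dilation invariance, $[b]_q\le C_q\delta$. This proves \ref{it:small}.

Moreover, $\rho(t)=P(m(t))$ with $m(t):=\sum_k\eta_k(t)(m_{k+1}-m_k)$. The total variation of $m$ is at most $2\eps$. Let $h(t)$ be the fraction of $[-\tau_K,\tau_K]$ that lies to the left of $t$. By concavity of $\omega$,
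\begin{equation*}
\norm{b(t)-b(s)}_\infty\lesssim\delta\,(h(t)-h(s))\le\omega\big(\eps h(t)-\eps h(s)\big).
\end{equation*}
So \ref{it:clock} holds if $\mu(t)$ is $\eps h(t)$ plus the variation of $m$ up to time $t$.

\emph{Step 2: amplification.} For $t\le-\tau_0$ let
\begin{equation*}
u(t,x):=\pi^{-1}\min\{1,(2+t/\tau)_+\}\sin(\pi x).
\end{equation*}
On this time interval the squared $L^2$-norm of $f:=\partial_tu-\partial_x(a\,\partial_xu)$ is bounded by a constant $C_\tau$ that depends only on $\tau$. For $-\tau_k\le t\le-\tau_{k+1}$ and $0\le k<K$ let
\begin{equation*}
w(t):=z_k\frac{\rho(t)}{\E_k\rho(t)},\qquad u(t,x):=\int_0^x\cos(\pi x')\,w(t)(\lambda x')\dd x' .
\end{equation*}
By \eqref{eq:martingale} the pieces fit together continuously, with $w(-\tau_0)=1$ and $w(-\tau_K)=z_K$. The function $w(t)(\lambda x)$ is even about $x=\frac12$, while $\cos(\pi x)$ is odd about this point. Hence $u(t,1)=0$.

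The flux $a\,\partial_xu=\cos(\pi x)\,(z_k/\E_k\rho(t))(\lambda x)$ involves only $\lambda_1,\dots,\lambda_k$. Thus
\begin{equation*}
\abs{\partial_x(a\,\partial_xu)}\le C_\rho\lambda_k .
\end{equation*}
Since $\E_kw(t)=z_k$ does not depend on $t$, we have $\E_k\partial_tw=0$. Also $\norm{\partial_tw}_{C^1}\le C_\rho\abs{\eta_k'}$, so \eqref{eq:oscillation} gives
\begin{equation*}
\abs{\partial_tu}\le C_\rho\abs{\eta_k'(t)}\sum_{j>k}\frac{\lambda_{j-1}}{\lambda_j}.
\end{equation*}
By \eqref{eq:scales}, the squared $L^2$-norm of $f$ over $[-\tau_0,-\tau_K]$ is at most $C_\rho\sigma$.

The function $U:=u(-\tau_K,\cdot)$ is smooth and does not depend on $N$. Applying \eqref{eq:oscillation} to $g=z_K^2-\E z_K^2$, we obtain
\begin{equation*}
\norm{U'}_{L^2}^2=\int_0^1\cos^2(\pi x)z_K^2(\lambda x)\dd x\ge\frac\Gamma2-C_\rho\sigma .
\end{equation*}
Fix $\sigma$ so small that $C_\rho\sigma\le\frac14$ in both estimates. Then $\norm{U'}_{L^2}^2\ge\Gamma/4$.

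\emph{Step 3: conversion.} For $\abs t\le\tau_K=:t_*$ let
\begin{equation*}
u(t,x):=U(x)+\delta N^{-1}\theta(N^2t)U'(x)\sin(Nx).
\end{equation*}
This respects the boundary conditions. On this interval $a=b$, and
\begin{align*}
\partial_tu&=\delta N\theta'(N^2t)U'\sin(Nx),\\
a\,\partial_xu&=U'\big(1-\delta\theta'(N^2t)\cos(Nx)\big)+\delta N^{-1}\theta(N^2t)\,b\,U''\sin(Nx).
\end{align*}
The terms of order $N$ in $f$ cancel. Since $\abs{\partial_xb}\lesssim N$, we get $\abs f\lesssim\norm U_{C^3}$ uniformly in $N$. The interval has length $2N^{-2}$, so its contribution to $\norm f_{L^2}^2$ tends to zero as $N\to\infty$. In contrast,
\begin{equation*}
\int_{-\tau_K}^{\tau_K}\int_0^1\abs{\partial_tu}^2\dd x\dd t=\delta^2\norm{\theta'}_{L^2}^2\int_0^1\abs{U'}^2\sin^2(Nx)\dd x\longrightarrow\frac{\delta^2}2\norm{\theta'}_{L^2}^2\norm{U'}_{L^2}^2 .
\end{equation*}
For large $N$ we conclude that
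\begin{equation*}
\norm f_{L^2}^2\le C_\tau+1,\qquad\norm{\partial_tu}_{L^2}^2\ge\frac{\delta^2}{16}\norm{\theta'}_{L^2}^2\,\Gamma .
\end{equation*}
This proves \ref{it:large} if $\Gamma$ is large enough in terms of $\tau$, $\eps$ and $\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:counter}}
Choose disjoint compact intervals $J_j\subset(0,1)$ and put $\eps_j:=2^{-j}\eps_0$, where $\eps_0\le\frac14$ and $C_0\eps_0\le\frac12$. Apply Lemma~\ref{lem:block} to $J_j$ and $\eps_j$, with the modulus $\omega/(2C_0)$, which also violates \eqref{eq:Dini}. Denote the resulting objects by $a_j$, $\mu_j$, $u_j$ and $t_j$, and define
\begin{equation*}
a:=1+\sum_{j\ge1}(a_j-1),\qquad\mu:=\sum_{j\ge1}\mu_j .
\end{equation*}
Both series converge uniformly, so $a$ and $\mu$ are continuous, and $\frac12\le a\le2$. For given $s\le t$, at most two of the differences $a_j(t)-a_j(s)$ are non-zero. Hence $\norm{a(t)-a(s)}_\infty\le\omega(\mu(t)-\mu(s))$. For $q>1$ every $[a_j]_q$ is finite, and $[a_j]_q\le C_q\eps_j$ for all large $j$. So $[a]_q<\infty$. This proves the first two assertions.

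Suppose that the weak solution of \eqref{eq:1d} satisfies $\partial_tu\in L^2$ for every $f\in L^2$. The linear map $f\mapsto\partial_tu$ is closed in $L^2$, because the weak solution depends continuously on $f$. By the closed graph theorem,
\begin{equation}\label{eq:closed-graph}
\norm{\partial_tu}_{L^2}\le C\norm f_{L^2}.
\end{equation}
Let $f_j:=\partial_tu_j-\partial_x(a_j\partial_xu_j)$ for $t<t_j$, and $f_j:=0$ afterwards. The function $u_j$ vanishes before $J_j$, and $a=a_j$ on $J_j$. So $u_j$ coincides on $(0,t_j)$ with the weak solution of \eqref{eq:1d} for $f_j$. Lemma~\ref{lem:block}~\ref{it:large} and \eqref{eq:closed-graph} give $\eps_j^{-1}<C$ for all $j$, which is impossible. \qed

\begin{remark}
Theorems~\ref{thm:main} and~\ref{thm:counter} together show that all symmetric forms of finite $\omega$-variation have maximal regularity if and only if \eqref{eq:Dini} holds. For $\omega(r)=r^{1/2}\abs{\log r}^{-\gamma}$ near $r=0$ this means $\gamma>1$. The freedom in the clock matters for the necessity: if $\mu(t)=t$, then $\gamma>1/2$ is already sufficient in the linear case by \cite{AO19}.

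The choice $q=2$ in Theorem~\ref{thm:counter} shows that the additional smallness condition in \cite{AO19} cannot be dropped. On the scale invariant line $W^{1/q,q}$, $1\le q<\infty$, only the endpoint $q=1$ guarantees maximal regularity. Our counterexample is linear, and we do not claim that \eqref{eq:Dini} is necessary for \eqref{intro:system} with a fixed $p\ne2$.
\end{remark}

\end{document}
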